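\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{quest}[lemma]{Question}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}

\begin{document}
\title{Arithmetic hyperbolic manifolds with balanced cusps stably bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
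\maketitle

\begin{abstract}
\noindent Let $M$ be an oriented arithmetic hyperbolic manifold of simplest type whose fundamental group consists of rational points of the orthogonal group. We show that some positive multiple of $M$ is an oriented \emph{geometric boundary} if and only if every cusp shape occurs in $M$ as often as its mirror image. There is no condition when $M$ is closed. The result applies to all arithmetic manifolds of even dimension, and to all $3$-manifolds that cover a Bianchi orbifold or are made of regular ideal tetrahedra. It determines the geometric cobordism group of these manifolds up to torsion, in every dimension.
\end{abstract}

\section{Introduction}

Throughout, hyperbolic manifolds are oriented, complete and of finite volume, and $n\geq 2$. A possibly disconnected hyperbolic $n$-manifold \emph{bounds geometrically} if there is an orientation-preserving isometry from it to the totally geodesic boundary of a hyperbolic $(n+1)$-manifold. Long and Reid asked which manifolds have this property \cite{LR1,LR2}. In dimension three the question also arises in the study of gravitational instantons \cite{Gibbons,RT}.

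There are obstructions. A closed $3$-manifold which bounds a compact hyperbolic $4$-manifold has integral $\eta$-invariant \cite{LR1}. In the cusped case, Kolpakov, Reid and Riolo \cite{KRR} observed that the cusps of a geometric boundary must be matched by orientation-reversing similarities. They deduced that the sibling of the figure-eight knot complement does not bound.

There are also many examples, see \cite{LR2,RT,KMT,CK,FKR}. The smallest cusped one in dimension three is the figure-eight knot complement, by a theorem of Slavich \cite{Slavich}. The usual method is to \emph{embed $M$ geodesically} in an $(n+1)$-manifold, cut along it, and close up the unwanted boundary with an orientation-reversing isometry. Embeddings were constructed by Martelli \cite{Martelli} for right-angled dodecahedral and octahedral manifolds, and by Kolpakov, Reid and Slavich \cite{KRS} for all the arithmetic manifolds that we call \emph{rational}. These are the manifolds $\Hy^n/\Gamma$ with $\Gamma$ an arithmetic subgroup of $\SO^+(f,k)$, where $f$ is an admissible quadratic form over a number field $k$ (Definition \ref{defn:rational}). They include every arithmetic manifold of even dimension, every manifold cover of a Bianchi orbifold and every orientable tetrahedral manifold.

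Write $-M$ for $M$ with the opposite orientation, and $mM$ for the union of $m$ copies of $M$, all with the \emph{same} orientation. An embedding shows that $M\sqcup -M$ bounds. If $M$ has no orientation-reversing isometry, this says nothing about $M$ or its multiples. We say that $M$ \emph{stably bounds} if $mM$ bounds geometrically for some $m\geq 1$.

The \emph{shape} of a cusp is the oriented similarity class of its flat section. The cusps of $M$ are \emph{balanced} if, for every shape $F$, there are as many cusps of shape $F$ as of shape $-F$. Our main result is that the cusps give the only stable obstruction.

\begin{teo}\label{teo:main}
A rational arithmetic hyperbolic $n$-manifold stably bounds if and only if its cusps are balanced. In particular every closed one stably bounds, and if $k\neq\Q$ the bounding $(n+1)$-manifold can be taken to be compact.
\end{teo}

More precisely, let $\Omega_n$ be the abelian group generated by the rational $n$-manifolds, modulo geometric boundaries. Call a flat manifold \emph{rational} if the Gram matrix of its translation lattice is proportional to a rational matrix. Let $\calF_{n-1}$ be the $\Q$-vector space spanned by the shapes of closed oriented rational flat $(n-1)$-manifolds, modulo the relations $F+(-F)=0$.

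\begin{teo}\label{teo:group}
Taking the sum of the cusp shapes defines an isomorphism $c\colon\Omega_n\otimes\Q\to\calF_{n-1}$.
\end{teo}

We do not determine the torsion of $\Omega_n$, and the proof gives no bound on $m$. The figure-eight sibling, whose cusp is hexagonal and hence balanced, shows that one cannot always take $m=1$.

The proof treats the extension of finite covers, from the boundary of a manifold to its interior, as a problem of linear algebra in the Burnside ring. There it becomes a question about intersections of conjugate subgroups in a profinite completion, which can be answered using a malnormality theorem of Wilton and Zalesskii \cite{WZ}.

Section \ref{sec:virtual} introduces virtual covers and gives a criterion for extending them. In Section \ref{sec:boundaries} we verify the criterion for geodesic hypersurfaces, and deduce that a virtual cover of degree zero which vanishes over the cusps is stably a boundary. In Section \ref{sec:cusps} we compute the contribution of a cusp and prove the two theorems.

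\section{Virtual covers}\label{sec:virtual}

We write $\wh\Gamma$ for the profinite completion of a finitely generated group $\Gamma$, and use a bar for closures in it. All our profinite groups have a countable base, and their actions on finite sets are continuous.

\begin{defn}
Let $G$ be a profinite group. We denote by $A(G)$ the $\Q$-vector space with basis the isomorphism classes of transitive finite $G$-sets. A finite $G$-set is identified with the sum of its orbits, and the one-point set is denoted by $1$. If $\Gamma=\pi_1M$, the elements of $A(\Gamma):=A(\wh\Gamma)$ are rational combinations of finite covers of $M$, and we call them \emph{virtual covers}.
\end{defn}

For a closed subgroup $K\leq G$ there is a linear restriction map $x\mapsto x|_K$. The \emph{mark} of $x=\sum a_iS_i$ at $K$ is
\[
x(K)=\sum a_i\,|S_i^K|,
\]
where $S_i^K$ is the set of fixed points. It depends only on the conjugacy class of $K$. The mark at the trivial subgroup is the \emph{degree} of $x$. The following fact goes back to Burnside, see \cite[Chapter 1]{tD}.

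\begin{lemma}\label{lemma:marks}
An element of $A(G)$ is determined by its marks. If $G$ is finite, every rational-valued function on the conjugacy classes of subgroups is the mark function of an element of $A(G)$.
\end{lemma}

\begin{proof}
Every element of $A(G)$ comes from a finite quotient, so we may assume that $G$ is finite. The set $(G/L)^K$ is non-empty exactly when $K$ is conjugate into $L$. If we list the conjugacy classes of subgroups by increasing order, the matrix $\big(|(G/L)^K|\big)$ is therefore triangular with non-zero diagonal.
\end{proof}

\begin{prop}\label{prop:extension}
Let $H_1,\dots,H_s$ be closed subgroups of a profinite group $G$, and let $x_i\in A(H_i)$. Suppose that $x_i(K)=0$ whenever $K$ is a closed subgroup of $H_i\cap gH_jg^{-1}$, where $g\in G$ and either $j\neq i$ or $g\notin H_i$. Then there is $y\in A(G)$ with $y|_{H_i}=x_i$ for all $i$.
\end{prop}

\begin{proof}
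Choose a base $U_1\geq U_2\geq\cdots$ of open normal subgroups, such that $H_i\cap U_1$ acts trivially on the sets occurring in $x_i$, for all $i$. For $K\leq H_i$ the mark $x_i(K)$ then depends only on $KU_1$. We claim that for some $m$ the following holds for all $i,j$ and all closed subgroups $K\leq H_i$, $L\leq H_j$:
\begin{equation}\label{eq:claim}
KU_m \text{ is conjugate to } LU_m \text{ in } G\quad\Longrightarrow\quad x_i(K)=x_j(L).
\end{equation}

Otherwise there are fixed indices $i,j$ and, for infinitely many $m$, closed subgroups $K_m\leq H_i$, $L_m\leq H_j$ and elements $g_m\in G$ with $K_mU_m=g_mL_mg_m^{-1}U_m$ and $x_i(K_m)\neq x_j(L_m)$. By a diagonal argument we may assume that, for each $t$, the images of $K_m$, $L_m$ and $g_m$ in $G/U_t$ are eventually constant. In the inverse limit we obtain closed subgroups $K\leq H_i$, $L\leq H_j$ and an element $g$ with $K=gLg^{-1}$. For large $m$ we have $KU_1=K_mU_1$ and $LU_1=L_mU_1$, so $x_i(K)\neq x_j(L)$. But these marks are equal if $i=j$ and $g\in H_i$, and in all other cases both vanish by hypothesis. This proves the claim.

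Fix $m$ as in \eqref{eq:claim}. Assign to a subgroup of $G/U_m$ the value $x_i(K)$ if it is conjugate to the image of a closed subgroup $K$ of some $H_i$, and the value $0$ if there is no such $K$. This is well defined by \eqref{eq:claim}. By Lemma \ref{lemma:marks} it is the mark function of some $y\in A(G/U_m)\subset A(G)$. The elements $y|_{H_i}$ and $x_i$ have the same marks, so they are equal.
\end{proof}

\begin{rem}\label{rem:malnormal}
The family $H_1,\dots,H_s$ is called \emph{malnormal} if $H_i\cap gH_jg^{-1}$ is trivial whenever $j\neq i$ or $g\notin H_i$. For a malnormal family, Proposition \ref{prop:extension} applies to arbitrary elements $x_i$ of degree zero.
\end{rem}

\section{Virtual covers and geodesic boundaries}\label{sec:boundaries}

Let $k\subset\R$ be a totally real number field with ring of integers $O_k$. A quadratic form $f$ over $k$ is \emph{admissible} if it has signature $(n,1)$ and its conjugates under the other embeddings of $k$ are positive definite. We identify the group of orientation-preserving isometries of $\Hy^n$ with $\SO^+(f,\R)$. Its subgroups commensurable with $\SO^+(f,O_k)$ are the \emph{arithmetic lattices of simplest type}. They are cocompact unless $k=\Q$ and $f$ is isotropic.

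\begin{defn}\label{defn:rational}
Let $\calL(f)$ be the set of torsion-free subgroups of $\SO^+(f,k)$ which are commensurable with $\SO^+(f,O_k)$. The manifolds $\Hy^n/\Gamma$ with $\Gamma\in\calL(f)$ are called \emph{rational}.
\end{defn}

This class is closed under finite covers. It is closed under change of orientation, because $\mathrm{O}^+(f,k)$ contains reflections.

\begin{rem}
For even $n$ all arithmetic manifolds are rational. For odd $n$ the universal mod $2$ abelian cover of any arithmetic manifold of simplest type is rational \cite[Section 4]{KRS}. A Bianchi group $\mathrm{PSL}_2(O_d)$ acts by integral isometries on the Hermitian $2\times 2$ matrices over $O_d$, so its torsion-free subgroups of finite index define rational manifolds. The Coxeter groups $[3,3,6]$ and $[3,4,4]$ also preserve integral forms. Hence orientable manifolds made of regular ideal tetrahedra, or of regular ideal octahedra, are rational.
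\end{rem}

We need the following known properties of these lattices.

\begin{teo}\label{teo:facts}
Let $\Delta$ be an arithmetic lattice of simplest type.
\begin{enumerate}
\item The group $\Delta$ is virtually compact special \cite{BHW,Wise} (see also \cite{Zalesskii}).
\item Every geometrically finite subgroup $H\leq\Delta$ is separable, and its closure in $\wh\Delta$ is $\wh H$. Some finite-index subgroup of $\Delta$ retracts onto a finite-index subgroup of $H$ \cite{BHW} (see also \cite{CDW,KRS}).
\item If $\Delta$ is torsion-free, then so is $\wh\Delta$ \cite{KRS,WZ}.
\end{enumerate}
\end{teo}

The next two statements are due to Kolpakov, Reid and Slavich \cite{KRS}.

\begin{lemma}\label{lemma:torsionfree}
Let $H$ be a geometrically finite subgroup of an arithmetic lattice $\Delta$ of simplest type. If $\wh H$ is torsion-free, then $H$ lies in a torsion-free subgroup of finite index in $\Delta$.
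\end{lemma}

\begin{proof}
The non-trivial torsion elements of $\Delta$ fall into finitely many conjugacy classes. Their conjugates in $\wh\Delta$ form a compact set disjoint from $\ol H=\wh H$. This set is then disjoint from $\ol HU$ for some open normal subgroup $U$, and we take $\Delta\cap\ol HU$.
\end{proof}

\begin{teo}\label{teo:embed}
A rational $n$-manifold $M$ embeds geodesically in an oriented arithmetic $(n+1)$-manifold $X$ of simplest type. If $k\neq\Q$, then $X$ is closed.
\end{teo}

This is what the proof of \cite[Theorem 1.1]{KRS} establishes. The group $\Gamma=\pi_1M$ lies in an arithmetic subgroup of $\SO^+(f\oplus\langle1\rangle,k)$, which may be taken torsion-free by Lemma \ref{lemma:torsionfree}. The self-intersections of $M$ are then removed using the separability of $\Gamma$.

\begin{defn}
Consider the free abelian group on the oriented isometry classes of connected rational $n$-manifolds, and regard disjoint unions as sums. The \emph{geometric cobordism group} $\Omega_n$ is its quotient by the subgroup generated by the unions which bound geometrically. The bounding manifolds are not required to be arithmetic. We put $V=\Omega_n\otimes\Q$, and write $[M]$ for the class of $M$ in $V$.
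\end{defn}

Cutting $X$ along $M$ shows that $[-M]=-[M]$.

\begin{lemma}\label{lemma:cancel}
A rational manifold $M$ stably bounds if and only if $[M]=0$.
\end{lemma}

\begin{proof}
One direction is clear. If $[M]=0$, then $mM=\partial W_1-\partial W_2$ in the free abelian group, for some $m\geq1$ and some possibly disconnected hyperbolic manifolds $W_1,W_2$ with totally geodesic boundary. Thus $\partial W_1$ is isometric to $mM\sqcup\partial W_2$ as an oriented manifold. Gluing $-W_2$ to $W_1$ along $\partial W_2$ leaves the boundary $mM$.
\end{proof}

To produce relations in $V$ we apply Proposition \ref{prop:extension} to boundary subgroups. Its hypothesis will follow from the next theorem of Wilton and Zalesskii \cite[Theorem 4.2 and Lemma 4.5; Section 3 for $r=0$]{WZ}, which rests on work of Haglund and Wise.

\begin{teo}\label{teo:WZ}
Let $G$ be a torsion-free, virtually compact special group which is hyperbolic relative to finitely generated abelian subgroups $Q_1,\dots,Q_r$.
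\begin{enumerate}
\item The family $\ol Q_1,\dots,\ol Q_r$ is malnormal in $\wh G$.
\item Let $H\leq G$ be relatively quasiconvex. Suppose that $H\cap gHg^{-1}$ is trivial or conjugate into some $Q_i$, for every $g\in G\setminus H$. Then $\ol H\cap g\ol Hg^{-1}$ is trivial or conjugate in $\wh G$ into some $\ol Q_i$, for every $g\in\wh G\setminus\ol H$.
\end{enumerate}
\end{teo}

By a \emph{cusp subgroup} of a lattice we mean the full stabiliser of a parabolic fixed point. These need not be abelian, but they become abelian in any neat subgroup of finite index. The next two results adapt Theorem \ref{teo:WZ} to our setting.

\begin{lemma}\label{lemma:cuspmal}
Let $\Gamma\in\calL(f)$, and let $P_1,\dots,P_s$ represent the conjugacy classes of its cusp subgroups. The family $\ol P_1,\dots,\ol P_s$ is malnormal in $\wh\Gamma$.
\end{lemma}

\begin{proof}
Let $\xi_i$ be the fixed point of $P_i$, and let $\Gamma_0$ be a neat normal subgroup of finite index. Suppose that $1\neq z\in\ol P_i\cap g\ol P_jg^{-1}$. Since $\wh\Gamma$ is torsion-free, we may replace $z$ by a power and assume that $z\in\ol\Gamma_0$. Write $g=u\gamma$ with $u\in\ol\Gamma_0$ and $\gamma\in\Gamma$. Then $z\in\ol Q\cap u\ol{Q'}u^{-1}$, where $Q$ and $Q'$ are the stabilisers of $\xi_i$ and $\gamma\xi_j$ in $\Gamma_0$. By Theorem \ref{teo:WZ}(1) for $\Gamma_0$, there is $\gamma_0\in\Gamma_0$ with $\gamma\xi_j=\gamma_0\xi_i$ and $u\gamma_0\in\ol Q$. Hence $i=j$ and $g=(u\gamma_0)(\gamma_0^{-1}\gamma)\in\ol P_i$.
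\end{proof}

Now let $M\subset X=\Hy^{n+1}/\Lambda$ be as in Theorem \ref{teo:embed}. We write $M=\Pi/\Gamma$, where $\Pi$ is a hyperplane and $\Gamma$ is its stabiliser in $\Lambda$. Distinct $\Lambda$-translates of $\Pi$ are disjoint. The closure $\ol\Gamma\leq\wh\Lambda$ is identified with $\wh\Gamma$.

\begin{prop}\label{prop:intersections}
Let $g\in\wh\Lambda\setminus\ol\Gamma$. Then $K=\ol\Gamma\cap g\ol\Gamma g^{-1}$ is trivial, or is conjugate \emph{in $\ol\Gamma$} into the closure of a cusp subgroup of $\Gamma$.
\end{prop}

\begin{proof}
Let $\rho\colon\Lambda_1\to\Gamma_1$ be a retraction, where $\Lambda_1\leq\Lambda$ and $\Gamma_1\leq\Gamma$ have finite index. Choose a neat normal subgroup $\Lambda_0$ of finite index in $\Lambda$, with $\Lambda_0\leq\Lambda_1$ and $g\notin\ol\Gamma\,\ol\Lambda_0$. Assume that $K\neq1$. As $\wh\Lambda$ is torsion-free, the open normal subgroup $K_0=K\cap\ol\Lambda_0$ of $K$ is also non-trivial.

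\medskip
\emph{Step 1: $K_0$ is conjugate in $\ol\Lambda_0$ into $\ol Q$, for a cusp subgroup $Q$ of $\Lambda_0$. In particular $K_0$ is abelian.}

Write $g=u\lambda$ with $u\in\ol\Lambda_0$ and $\lambda\in\Lambda$. Since $\lambda\notin\Gamma\Lambda_0$, the hyperplanes $\Pi$ and $\Pi'=\lambda\Pi$ lie in different $\Lambda_0$-orbits. Let $B$ and $B'$ be their stabilisers in $\Lambda_0$, so that $K_0=\ol B\cap u\ol{B'}u^{-1}$. To handle both subgroups at once, put
\[
G=\Lambda_0*\langle t\rangle,\qquad H=\langle B,\,tB't^{-1}\rangle=B*tB't^{-1},
\]
where $t$ has infinite order. The group $G$ is torsion-free and hyperbolic relative to the cusp subgroups of $\Lambda_0$. It is virtually the free product of a compact special group and a finitely generated free group, so it is virtually compact special. The subgroups $B$ and $B'$ are geometrically finite, hence relatively quasiconvex in $\Lambda_0$. A geodesic in the relative Cayley graph of $G$ between two elements of $H$ consists of $t$-edges and of translates of geodesics in $\Lambda_0$ with both ends in $B$ or both in $B'$. Therefore $H$ is relatively quasiconvex.

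We check the remaining hypothesis of Theorem \ref{teo:WZ}(2). Let $T$ be the Bass--Serre tree with vertex set $G/\Lambda_0$ and edge set $G$, the edge $\gamma$ joining $\gamma\Lambda_0$ to $\gamma t\Lambda_0$. The edges which belong to $H$ form an $H$-invariant subtree $T_H$, because $H$ is generated by subgroups fixing the ends of the edge $1$. If $\gamma\notin H$, then $T_H$ and $\gamma T_H$ share no edge, and $J=H\cap\gamma H\gamma^{-1}$ preserves both. If the two subtrees are disjoint, $J$ fixes the path between them and is trivial. Otherwise $J$ fixes their unique common vertex, which we translate to the vertex $\Lambda_0$.

The translates of $T_H$ through that vertex are the trees $\mu T_H$ with $\mu\in\Lambda_0/B$, and $\mu t^{-1}T_H$ with $\mu\in\Lambda_0/B'$. They correspond $\Lambda_0$-equivariantly and bijectively to the hyperplanes $\mu\Pi$ and $\mu\Pi'$. So $J$ is conjugate to a subgroup of $\Lambda_0$ which preserves each of two disjoint hyperplanes. If these have a common perpendicular, the subgroup fixes its ends and is trivial. If they are tangent at infinity, it fixes the point of tangency. It then contains no loxodromic element, whose axis would lie in both hyperplanes, and so it is trivial or lies in a cusp subgroup.

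The exponent sum of $t$ modulo $2$ vanishes on $H$ and on $\Lambda_0$, so $h=ut^{-1}$ does not lie in $\ol H$. Since $K_0\leq\ol H\cap h\ol Hh^{-1}$, Theorem \ref{teo:WZ}(2) conjugates $K_0$ into some $\ol Q$ by an element of $\wh G$. Applying the retraction $\wh G\to\wh\Lambda_0$ completes Step 1.

\medskip
\emph{Step 2: a non-trivial element of $K_0$ is conjugate in $\ol\Gamma$ into $\ol P$, for a cusp subgroup $P$ of $\Gamma$.}

Take $1\neq z\in K_0\cap\ol\Gamma_1$, and write $z=awa^{-1}$ with $a\in\ol\Lambda_0$ and $w\in\ol Q$. Extending $\rho$ continuously, we get $z=\rho(z)=\rho(a)\rho(w)\rho(a)^{-1}$. Thus $z$ is conjugate in $\ol\Gamma$ into the closure of $\rho(Q)$. This is a non-trivial abelian subgroup of $\Gamma$, so either it lies in a cusp subgroup, as required, or it is generated by a loxodromic element.

In the second case, using $\wh\Lambda=\ol\Lambda_0\Lambda$, we see that a non-trivial power of $z$ is conjugate in $\ol\Lambda_0$ into $\ol C$, where $C$ is a maximal loxodromic cyclic subgroup of $\Lambda_0$. The group $\Lambda_0$ is hyperbolic relative to its cusp subgroups together with $C$ \cite[Corollary 1.7]{Osin}. The same power of $z$ is also conjugate into $\ol Q$, which contradicts Theorem \ref{teo:WZ}(1).

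\medskip
\emph{Step 3.} After conjugating $K$ in $\ol\Gamma$, we have $1\neq z\in K_0\cap\ol P$. The subgroup $\ol P$ is malnormal in $\ol\Gamma$ by Lemma \ref{lemma:cuspmal}. As $K_0$ centralises $z$, we get $K_0\leq\ol P$. As $K$ normalises $K_0$, we get $K\leq\ol P$.
\end{proof}

A virtual cover $x=\sum a_iM_i$ of $M$ has a class $[x]=\sum a_i[M_i]\in V$, where each cover carries the lifted orientation.

\begin{prop}\label{prop:key}
Let $x$ be a virtual cover of a rational manifold $M$. If $x$ has degree zero and restricts to zero on every cusp subgroup, then $[x]=0$.
\end{prop}

\begin{proof}
Cut $X$ along $M$, and let $Y$ be the component containing the copy of $M$ whose boundary orientation is the given one. Its fundamental group $G\leq\Lambda$ is the stabiliser of a component $R$ of $\Hy^{n+1}\setminus\Lambda\Pi$ adjacent to $\Pi$. Let $\ol G$ be the closure of $G$ in $\wh\Lambda$.

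Suppose that $M$ does not separate $X$, so that $\partial Y=M\sqcup-M$. The two boundary subgroups are $\Gamma$ and $\Gamma'=\tau\Gamma\tau^{-1}$, where $\tau\in\Lambda$ is such that $\tau R$ is adjacent to $R$ across $\tau\Pi$. Intersection with $M$ defines a homomorphism $\Lambda\to\Z/2$ which vanishes on $G$ but not on $\tau$. Hence $g\tau\notin\ol\Gamma$ for all $g\in\ol G$.

We apply Proposition \ref{prop:extension} in $\ol G$, with $H_1=\ol\Gamma$, $x_1=x$, $H_2=\ol{\Gamma'}$ and $x_2=0$. The hypothesis on $x_2$ is automatic. Each subgroup $K$ at which the mark of $x_1$ has to vanish lies in $\ol\Gamma\cap g'\ol\Gamma g'^{-1}$, where $g'\in\{g,g\tau\}$ is not in $\ol\Gamma$. By Proposition \ref{prop:intersections}, $K$ is trivial or conjugate in $\ol\Gamma$ into the closure of a cusp subgroup. In both cases $x(K)=0$.

We obtain a rational combination $\sum b_jY_j$ of finite covers of $Y$ which restricts to $x$ over the boundary component $M$, and to zero over the other one. Each $Y_j$ is a hyperbolic manifold whose boundary is totally geodesic and has rational components. Therefore
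\[
[x]=\sum b_j[\partial Y_j]=0.
\]
If $M$ separates $X$, the same argument applies with $H_2$ omitted.
\end{proof}

\section{Cusp shapes and the cobordism group}\label{sec:cusps}

For closed manifolds, Proposition \ref{prop:key} says that a cover of degree $d$ has $d$ times the class of its base. For cusped manifolds there is a correction at each cusp, and we now show that it depends only on shapes.

Suppose that $k=\Q$ and that $f$ is isotropic. We may write $f=q(x)-2yz$, with $q$ positive definite on $\Q^{n-1}$. Identify $\partial\Hy^n$ with $\R^{n-1}\cup\{\infty\}$ by sending $x\in\R^{n-1}$ to the null line through $(x,q(x)/2,1)$, and give $\R^{n-1}$ the Euclidean metric $q$. The parabolic fixed points of any $\Gamma\in\calL(f)$ are the points $\xi\in\Q^{n-1}\cup\{\infty\}$. We write $\Gamma_\xi$ for the stabiliser.

Let $\calC$ be the group of isometries of $\Hy^n$ induced by rational matrices which multiply $f$ by a positive scalar, and let $\varepsilon\colon\calC\to\{\pm1\}$ be the orientation character. The group $\calC$ acts on $\calL(f)$ by conjugation. By Witt's theorem it is transitive on the parabolic fixed points. Its stabiliser $\calC_\infty$ consists of \emph{all} similarities $x\mapsto Ax+b$ with rational coefficients. Indeed, rational translations lie in $\SO^+(f,\Q)$, and if $q\circ A=\mu q$, then $x\mapsto Ax$ is induced by $(x,y,z)\mapsto(Ax,\mu y,z)$.

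Let $\calP_\xi$ be the set of finite-index subgroups of the groups $\Gamma_\xi$, as $\Gamma$ ranges over $\calL(f)$. For $P\in\calP_\xi$, let $F(P)$ be the shape of the quotient by $P$ of a horosphere centred at $\xi$, oriented as the boundary of its horoball. For $g\in\calC$ we have $F(gPg^{-1})=\varepsilon(g)F(P)$. The shapes $F(P)$ are rational, and we call them the \emph{shapes of $f$}.

\begin{lemma}\label{lemma:shapes}
The following hold.
\begin{enumerate}
\item If $P,P'\in\calP_\infty$ and $F(P')=\epsilon F(P)$ with $\epsilon=\pm1$, then $P'=gPg^{-1}$ for some $g\in\calC_\infty$ with $\varepsilon(g)=\epsilon$.
\item Every rational shape is a shape of some $f$, which is unique up to rational equivalence and positive rational scaling.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A similarity $x\mapsto Ax+b$ of sign $\epsilon$ conjugates $P$ to $P'$. The matrix $A$ is rational, since it maps one translation lattice onto the other. With $A$ fixed, the condition that each generator of $P$ be conjugated to its given image is a system of linear equations in $b$ with rational coefficients. It has a real solution, hence a rational one.

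(2) The existence part is essentially due to Long--Reid \cite{LR3} and McReynolds \cite{McR}. Take a basis of the translation lattice, and rescale so that its Gram form $q$ is rational. For a suitable origin, the Bieberbach group $P$ consists of affine maps with rational coefficients, so $P\leq\SO^+(f,\Q)$ for $f=q-2yz$. A finite-index subgroup of $P$ is integral, so $P$ preserves a lattice in $\Q^{n+1}$ and lies in an arithmetic subgroup of $\SO^+(f,\Q)$. The profinite completion of a Bieberbach group is torsion-free. By Lemma \ref{lemma:torsionfree}, $P$ lies in some $\Gamma\in\calL(f)$, and so $P\in\calP_\infty$. For uniqueness, the shape determines $q$ up to equivalence and scaling, and the form $-2yz$ is equivalent to all its non-zero rational multiples.
\end{proof}

The next lemma is the oriented form of the obstruction in \cite{KRR}.

\begin{lemma}\label{lemma:necessary}
The sum of the cusp shapes defines a linear map $c\colon V\to\calF_{n-1}$. We have $c[M]=0$ if and only if the cusps of $M$ are balanced.
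\end{lemma}

\begin{proof}
The cusp sections of $\partial W$ are the boundary components of the cusp sections of $W$, which are compact oriented flat manifolds with totally geodesic boundary. If such a section has non-empty boundary, it is a product $F\times I$ or a twisted interval bundle \cite[Section 2]{KRR}. In the first case it contributes $F+(-F)=0$. In the second its boundary has an orientation-reversing isometry, and so is zero in $\calF_{n-1}$. The last assertion holds because a basis of $\calF_{n-1}$ is obtained by choosing one shape from each pair $\{F,-F\}$ with $F\neq-F$.
\end{proof}

Let $\Gamma\in\calL(f)$, and let $P$ have finite index in $\Gamma_\xi$. By Lemma \ref{lemma:cuspmal}, Theorem \ref{teo:facts}(2) and Remark \ref{rem:malnormal}, there is a virtual cover $x\in A(\Gamma)$ with
\[
x|_{\Gamma_\xi}=\Gamma_\xi/P-[\Gamma_\xi:P]\cdot 1
\]
which restricts to zero at every other cusp of $\Hy^n/\Gamma$. By Proposition \ref{prop:key}, its class
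\[
D_\Gamma(P)=[x]\in V
\]
does not depend on the choice of $x$. Clearly $D_\Gamma(\Gamma_\xi)=0$. Since $[-M]=-[M]$, we have
\begin{equation}\label{eq:equivariance}
D_{g\Gamma g^{-1}}(gPg^{-1})=\varepsilon(g)D_\Gamma(P)\qquad\text{for } g\in\calC.
\end{equation}

Suppose next that $\Gamma'\leq\Gamma$ has finite index and that $P\leq\Gamma'_\xi$. The virtual cover which defines $D_{\Gamma'}(P)$ can be regarded as a virtual cover of $\Hy^n/\Gamma$, with the same class. As such it restricts to $\Gamma_\xi/P-[\Gamma'_\xi:P]\cdot\Gamma_\xi/\Gamma'_\xi$ at $\xi$, and to zero at the other cusps. Proposition \ref{prop:key} gives
\begin{equation}\label{eq:transitivity}
D_{\Gamma'}(P)=D_\Gamma(P)-[\Gamma'_\xi:P]\,D_\Gamma(\Gamma'_\xi).
\end{equation}

\begin{prop}\label{prop:potential}
There is a linear map $\psi\colon\calF_{n-1}\to V$ such that, for all $f$, $\Gamma$, $\xi$ and $P$ as above,
\begin{equation}\label{eq:potential}
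D_\Gamma(P)=\psi(F(P))-[\Gamma_\xi:P]\,\psi(F(\Gamma_\xi)).
\end{equation}
\end{prop}

\begin{proof}
Forms that differ by equivalence and scaling define the same manifolds. By Lemma \ref{lemma:shapes}(2) we can therefore define $\psi$ on the shapes of one form $f$ at a time.

For $P\in\calP_\infty$ let $v(P)$ be the index of $P$ relative to $\Z^{n-1}$, that is, the rational number $\mathrm{vol}(\R^{n-1}/P)/\mathrm{vol}(\R^{n-1}/\Z^{n-1})$. We regard $D_\Gamma$ as a function on the finite-index subgroups of $\Gamma_\infty$. Call $\phi\colon\calP_\infty\to V$ a \emph{potential} if, for every $\Gamma\in\calL(f)$, there is $a_\Gamma\in V$ such that $\phi=D_\Gamma+v\,a_\Gamma$ on the domain of $D_\Gamma$. Evaluating at $\Gamma_\infty$ to find $a_\Gamma$, we see that a potential satisfies
\begin{equation}\label{eq:phi}
D_\Gamma(P)=\phi(P)-[\Gamma_\infty:P]\,\phi(\Gamma_\infty).
\end{equation}

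Potentials exist. Indeed, by \eqref{eq:transitivity} applied to $\Gamma'=\Gamma^1\cap\Gamma^2$, any two functions $D_{\Gamma^1}$ and $D_{\Gamma^2}$ differ on their common domain by $v\,a$, for some $a\in V$. Fix $\Gamma^0$, and choose each $a_\Gamma$ so that $D_\Gamma+v\,a_\Gamma$ agrees with $D_{\Gamma^0}$ where both are defined. Two of these corrected functions, for $\Gamma^1$ and $\Gamma^2$, differ by some $v\,a$ and agree at $(\Gamma^0\cap\Gamma^1\cap\Gamma^2)_\infty$. So they agree on their common domain, and together they define a potential. Since any two domains meet, all other potentials are obtained from it by adding $v\,a$ with $a\in V$.

By \eqref{eq:equivariance}, the group $\calC_\infty$ acts on potentials by $(g\phi)(P)=\varepsilon(g)\phi(g^{-1}Pg)$. If $g$ multiplies Euclidean volumes by $\nu(g)\in\Q$, then
\[
g(\phi+v\,a)=g\phi+\varepsilon(g)\nu(g)^{-1}\,v\,a.
\]
The dilation $\delta(x)=2x$ has $\nu(\delta)=2^{n-1}\neq1$, so it fixes exactly one potential $\phi$. Every linear element of $\calC_\infty$ commutes with $\delta$, and therefore fixes $\phi$. If $\tau$ is a rational translation, write $\tau\phi=\phi+v\,a$. The relation $\tau^2=\delta\tau\delta^{-1}$ gives $2a=2^{1-n}a$, so $a=0$. Thus $\phi$ is fixed by all of $\calC_\infty$.

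By Lemma \ref{lemma:shapes}(1), the formula $\psi(F(P))=\phi(P)$ defines a function on the shapes of $f$, and $\psi(-F)=-\psi(F)$. For $\xi=\infty$, equation \eqref{eq:potential} is \eqref{eq:phi}. The general case follows from \eqref{eq:equivariance} by moving $\xi$ to $\infty$.
\end{proof}

We can now prove the two theorems of the introduction.

\begin{proof}[Proof of Theorem \ref{teo:group}]
For a rational manifold $M=\Hy^n/\Gamma$, over any field $k$, put
\[
e(M)=[M]-\psi(c[M])\in V.
\]
We first show that
\begin{equation}\label{eq:multiplicative}
e(M')=d\,e(M)\qquad\text{for every connected cover } M'\to M \text{ of degree } d.
\end{equation}
Let $x=M'-d\cdot1\in A(\Gamma)$. If $M$ is closed, then $[x]=0$ by Proposition \ref{prop:key}, which is \eqref{eq:multiplicative}. Otherwise let $\xi_1,\dots,\xi_s$ represent the cusps of $M$. The cusps of $M'$ over the $i$-th one are given by subgroups $P_{ij}\leq\Gamma_{\xi_i}$, whose indices $d_{ij}$ satisfy $\sum_jd_{ij}=d$. The restriction of $x$ to $\Gamma_{\xi_i}$ is $\sum_j(\Gamma_{\xi_i}/P_{ij}-d_{ij}\cdot1)$. Propositions \ref{prop:key} and \ref{prop:potential} give
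\[
[M']-d[M]=\sum_{i,j}D_\Gamma(P_{ij})=\psi(c[M'])-d\,\psi(c[M]),
\]
which is again \eqref{eq:multiplicative}.

Let $\sigma\in\mathrm{O}^+(f,k)$ be a reflection. The subgroup $\Gamma'=\Gamma\cap\sigma\Gamma\sigma$ has finite index in $\Gamma$ and is normalised by $\sigma$. So $M'=\Hy^n/\Gamma'$ has an orientation-reversing isometry, whence $[M']=0$ and $e(M')=0$. By \eqref{eq:multiplicative}, $e(M)=0$. Therefore $\psi\circ c$ is the identity of $V$, and $c$ is injective.

For surjectivity we use the expanding self-covers of flat manifolds found by Epstein and Shub \cite{ES}. By Lemma \ref{lemma:shapes}(2), any rational shape is $F(P)$ for a finite-index subgroup $P$ of some $\Gamma_\infty$. Choose an integer $\ell\geq2$ such that $(\ell-1)b$ lies in the translation lattice of $P$, for every element $x\mapsto Ax+b$ of $P$. Conjugation by $x\mapsto\ell x$ takes that element to $x\mapsto Ax+\ell b$. It therefore takes $P$ to a subgroup $P'\leq P$ of index $\ell^{n-1}$, with the same shape. By the definition of $D_\Gamma$,
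\[
c\big(D_\Gamma(P')-\ell^{n-1}D_\Gamma(P)\big)=F(P')-\ell^{n-1}F(P)=(1-\ell^{n-1})F(P).
\]
So $F(P)$ lies in the image of $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
By Lemma \ref{lemma:cancel}, Theorem \ref{teo:group} and Lemma \ref{lemma:necessary},
\[
M\text{ stably bounds}\iff[M]=0\iff c[M]=0\iff\text{the cusps of $M$ are balanced}.
\]
If $k\neq\Q$, every relation used to prove $[M]=0$ is the boundary of a finite cover of a closed manifold cut along a hypersurface. So $W_1$ and $W_2$ in Lemma \ref{lemma:cancel} can be taken compact, and then so is the result of gluing them.
\end{proof}

\begin{example}
Let $n=3$. A flat torus is rational exactly when its modulus $\tau$ is imaginary quadratic, and its mirror image has modulus $-\bar\tau$. Hence $\Omega_3\otimes\Q$ has a basis indexed by the imaginary quadratic points of the upper half-plane with $0<\mathrm{Re}\,\tau<1/2$ and $|\tau|>1$. A one-cusped rational $3$-manifold stably bounds if and only if its cusp is rectangular or rhombic. The Whitehead link complement stably bounds, since it covers a Bianchi orbifold and has rectangular cusps. A multiple of the Seifert--Weber space bounds a compact hyperbolic $4$-manifold, since the Coxeter group $[5,3,5]$ preserves an admissible form over the integers of $\Q(\sqrt5)$.
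\end{example}

\begin{example}
Let $n$ be even. The map $x\mapsto-x$ reverses the orientation of $\R^{n-1}$, so every arithmetic $n$-manifold whose cusp sections are tori stably bounds. For $n=4$ this map, with a suitable origin, also normalises the groups of the half-turn and Hantzsche--Wendt flat manifolds. So an arithmetic $4$-manifold stably bounds if and only if its cusps with cyclic holonomy of order $3$, $4$ or $6$ are balanced.
\end{example}

Whether a balanced manifold itself bounds is a question about the torsion of $\Omega_n$, which is lost when the table of marks is inverted. The first case to consider is the converse of the theorem of Long and Reid.

\begin{quest}
Let $M$ be a closed rational $3$-manifold, defined over $k\neq\Q$, with $\eta(M)\in\Z$. Does $M$ bound geometrically?
\end{quest}

\end{document}
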